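# Limit shapes and Airy$_\beta$ edge universality for Jack measures with arbitrary specializations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimitrov, Gao, Gu and Niedernhofer found the limiting particle density for six families of Jack measures with homogeneous specializations. We prove one density formula for arbitrary pairs of Jack-positive specializations. We then show, for every $\beta>0$, that at a regular edge the first rows converge to the Airy$_\beta$ point process. One critically tuned parameter produces the Bloemendal–Virág deformation. The associated Jack processes converge to the Airy$_\beta$ line ensemble in finite-dimensional distributions. The edge results follow from an operator-norm comparison with the Gaussian $\beta$-ensemble.

## 1. Introduction

Fix $\theta>0$ and put $\beta=2\theta$. Let $P_\lambda,Q_\lambda$ be the Jack symmetric functions with parameter $1/\theta$ and their duals [Mac, VI.10]. By [KOO], a Jack-positive specialization $\rho$ is given by $\gamma\ge0$ and summable sequences $\alpha_i,\hat\alpha_i\ge0$ through

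$$\theta p_k(\rho)=\int t^{k-1}\sigma_\rho(dt),\qquad \sigma_\rho=\theta\gamma\,\delta_0+\theta\sum_i\alpha_i\delta_{\alpha_i}+\sum_i\hat\alpha_i\delta_{-\hat\alpha_i}.$$

The Jack measure is $\mathbb P_{\rho,\rho'}(\lambda)\propto Q_\lambda(\rho)P_\lambda(\rho')$, defined when these weights are summable. It is symmetric in $\rho$ and $\rho'$.

### 1.1 Previous results

For $\theta=1$ the measure is determinantal and can be analyzed by steepest descent [Ok]. For general $\theta$, the following is known.

**Limit shapes.** The main theorem of [DGGN] gives explicit densities when $\sigma_\rho$ and $\sigma_{\rho'}$ are point masses. Laws of large numbers in terms of moments were proved by Huang [Hu] when one specialization is homogeneous, by Moll [Mo] when $\rho=\rho'$, and by Cuenca, Dołęga and Moll [CDM] when one specialization is Plancherel.

**Edge limits.**

- Guionnet and Huang [GH] proved edge universality for discrete $\beta$-ensembles with $\beta\ge1$. This is applied in [DGGN] to one of the six families.
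- J. Xu [Xu] treated Jack processes on partitions with at most $N$ rows, driven by specializations with nonnegative power sums. He proved multi-time convergence of edge moments for all $\beta>0$. He identified the limit with Airy$_\beta$ at a single time for $\beta\ge1$.
- Huang, S. Xu and Y. Xu [HXX] proved convergence to the Airy$_\beta$ line ensemble for all $\beta>0$, for a class of dynamics including Jack processes with Bernoulli steps. Plancherel and geometric steps are not covered.

To our knowledge, no edge theorem for general $\beta$ was known when both specializations are inhomogeneous.

### 1.2 New results

Let $N\to\infty$ along a sequence of positive reals, and let $\lambda$ have law $\mathbb P_{\rho_N,\rho_N'}$. Put $\sigma_N=\sigma_{\rho_N}/N$ and $\sigma_N'=\sigma_{\rho_N'}/N$.

**Assumption (L).** We have $\sigma_N\to\sigma$ and $\sigma_N'\to\sigma'$ weakly. The limits are nonzero finite measures with compact support, and $tt'<1$ for all $t\in\operatorname{supp}\sigma$, $t'\in\operatorname{supp}\sigma'$.

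The last condition generalizes the condition $ab<1$ of [DGGN]. Define

$$v=v^++v^-,\qquad v^+(z)=\int\frac{z\,\sigma(dt)}{1-tz},\qquad v^-(z)=\int\frac{\sigma'(dt)}{z-t},$$

and define $v_N$ likewise from $\sigma_N,\sigma_N'$. The real numbers $c\neq0$ with $ct<1$ and $t'/c<1$ for all $t\in\operatorname{supp}\sigma$, $t'\in\operatorname{supp}\sigma'$ form two nonempty open intervals $I_-\subset(-\infty,0)$ and $I_+\subset(0,\infty)$. Choose $c_\pm\in I_\pm$ and set

$$\omega=\frac{z-c_-}{c_+-z},\qquad F(\omega)=\omega\,\bigl(v(c_+)-v(z)\bigr).$$

We will see that $F$ maps the upper half-plane $\mathbb H$ into itself. For $x<v(c_+)$, the iterates of $F/(v(c_+)-x)$ converge to a point $\omega(x)\in\mathbb H\cup\mathbb R$, its Denjoy–Wolff point. Let $z(x)$ be the corresponding value of $z$. For $x\ge v(c_+)$ put $z(x)=c_+$.

**Theorem 1 (limit shape).** Under (L), the measures $N^{-1}\sum_{i\ge1}\delta_{(\lambda_i-\theta i)/N}$ converge vaguely in probability to the measure with density

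$$f(x)=\frac{\arg z(x)}{\pi\theta}\qquad\text{for a.e. }x.$$

If $v(z)=x$ has a solution in $\mathbb H$, that solution is unique and equals $z(x)$. At almost every other $x$, the density is $0$ or $1/\theta$ according to the sign of $z(x)$.

For point masses the equation $v(z)=x$ is quadratic, which gives the six arccosine formulas of [DGGN]. For example, in their Case II and their notation, $\sigma=\theta a\delta_a$, $\sigma'=\mathsf mb\,\delta_{-b}$, and the equation is

$$a(x+\theta)z^2-\bigl[(1-ab)x+ab(\mathsf m-\theta)\bigr]z+b(\mathsf m-x)=0.$$

Say that the parameters are *separated by* $(c_-,c_+)$ if there is $\delta>0$ such that, for all large $N$,

$$c_\pm t\le1-\delta,\qquad t'/c_\pm\le1-\delta\qquad(t\in\operatorname{supp}\sigma_N,\ t'\in\operatorname{supp}\sigma_N').$$

**Assumption (E).** Assumption (L) holds, $v'(z_*)=0$ for some $z_*\in I_+$, and the parameters are separated by $(c_-,z_*)$ for some $c_-\in I_-$.

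A critical point exists, for instance, whenever the largest points of both limiting supports are nonnegative atoms. Separation is automatic when the supports do not depend on $N$. We will see that $v''(z_*)>0$, so $v_N$ has a unique critical point $z_N$ near $z_*$, and $z_N\to z_*$. Put

$$E_N=Nv_N(z_N),\qquad s_N=\bigl(\tfrac12\theta^2z_*^2v''(z_*)N\bigr)^{1/3}.$$

For $w\in(-\infty,\infty]$, let $-\mathfrak a_1^w<-\mathfrak a_2^w<\cdots$ be the eigenvalues of the stochastic Airy operator $-\partial_x^2+x+\frac2{\sqrt\beta}B'(x)$ on $\mathbb R_+$, with boundary condition $g'(0)=wg(0)$. The Dirichlet case $w=\infty$ is the Airy$_\beta$ point process [RRV]. The case of finite $w$ is from [BV].

**Theorem 2 (edge universality).** Let $\beta>0$ and assume (E).

**(a)** In finite-dimensional distributions,
$$\Bigl(\frac{\lambda_i-E_N}{s_N}\Bigr)_{i\ge1}\Rightarrow(\mathfrak a_i^\infty)_{i\ge1}.$$

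**(b)** Add to $\rho_N'$ one further $\alpha$-parameter $\alpha_N^\circ$ with $\theta^{-1}s_N(1-\alpha_N^\circ/z_N)\to w\in\mathbb R$, keeping $z_N,E_N,s_N$ unchanged. Then the limit is $(\mathfrak a_i^w)_{i\ge1}$.

In Case II of [DGGN], (E) is exactly $\mathsf m>ab\theta$. Their additional assumptions $\beta\ge1$ and $ab\mathsf m\ne\theta$ are therefore unnecessary.

Next let $Y$ be the $n$-particle Dyson Brownian motion $dY_i=dB_i+\theta\sum_{j\neq i}(Y_i-Y_j)^{-1}dT$, started from zero. By [GXZ, Theorems 1.5–1.6], for every $\beta>0$,

$$n^{1/6}\Bigl(\frac{Y_i(T)}{\sqrt{\theta T}}-2\sqrt n\Bigr)\Big|_{T=1+2\tau n^{-1/3}}\Rightarrow\mathcal A_i(\tau)\tag{1}$$

in finite-dimensional distributions. The limit is the Airy$_\beta$ line ensemble, and (1) fixes our normalization of it.

Given Jack-positive specializations $\pi_N^1,\dots,\pi_N^p,\rho_N'$, the ascending Jack process has weights

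$$Q_{\lambda^1}(\pi_N^1)\,Q_{\lambda^2/\lambda^1}(\pi_N^2)\cdots Q_{\lambda^p/\lambda^{p-1}}(\pi_N^p)\,P_{\lambda^p}(\rho_N').$$

The law of $\lambda^j$ is $\mathbb P_{\rho_N^j,\rho_N'}$, where $\rho_N^j$ is the union of $\pi_N^1,\dots,\pi_N^j$.

**Theorem 3 (several times).** Let $\beta>0$. Suppose all pairs $(\rho_N^j,\rho_N')$ satisfy (E) with the same $\sigma,\sigma',c_-$, and that
$$\theta^{-1}s_N(1-z_N^j/z_N^1)\to\tau_j,\qquad 0=\tau_1<\dots<\tau_p.$$
Then $\bigl((\lambda_i^j-E_N^j)/s_N\bigr)_{i,j}\Rightarrow(\mathcal A_i(\tau_j))_{i,j}$ in finite-dimensional distributions.

**Corollary 4 (fixed size).** Assume (E), with $\rho_N'$ the Plancherel specialization $\gamma=N\gamma_0$. Then Theorem 2(a) also holds conditionally on $|\lambda|=k_N$, for any integers $k_N=\theta N\gamma_0p_1(\rho_N)+O(N)$. In particular, under the Jack–Plancherel measure on partitions of $k$, for every $\beta>0$,

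$$\Bigl(\frac{\lambda_i-2\sqrt{\theta k}}{\theta^{5/6}k^{1/6}}\Bigr)_{i\ge1}\Rightarrow(\mathfrak a_i^\infty)_{i\ge1}.$$

We do not treat interior or saturated edges. Unlike [HXX], we do not prove convergence uniformly in time.

**Method and credit.** We use the Nazarov–Sklyanin operator [NS] and Moll's observation [Mo] that its leading part is a Toeplitz operator. Xu [Xu] first used this operator at the edge, through lattice paths. Gaussian edge moments were computed with Dunkl operators in [GXZ], and the link between the two kinds of operators appears in [SV]. The use of Laplace transforms at the edge goes back to Soshnikov [So].

Our main step is a comparison of the two operators in norm. It needs neither positivity of path weights nor a rigidity estimate.

## 2. A moment formula

### 2.1 Transition measures

Kerov's transition measure [Ke] is the probability measure $\mu_\lambda$ with Cauchy transform

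$$G_\lambda(u)=\int\frac{\mu_\lambda(dx)}{u-x}=\frac1u\prod_{i\ge1}\frac{(u-\lambda_i+\theta i)(u+\theta i-\theta)}{(u-\lambda_i+\theta i-\theta)(u+\theta i)}.$$

Write $M_k(\lambda)$ for its moments. Let $\chi_\lambda$ be the indicator of the disjoint union $\bigcup_{i\geq1}[\lambda_i-\theta i,\lambda_i-\theta i+\theta)$, and let $\mathsf P_u(x)=\operatorname{Im}u/|u-x|^2$. Then

$$-\arg G_\lambda(u)=\int\mathsf P_u\,\chi_\lambda\,dx\quad(u\in\mathbb H),\qquad \mu_\lambda(\{\lambda_1\})\ge\frac\theta{\lambda_1+\theta}.\tag{2}$$

The first formula follows by taking arguments in the product. For the second, take the residue at $u=\lambda_1$, where every factor with $i\ge2$ is at least $1$.

### 2.2 Operators

Let $\Lambda=\mathbb C[p_1,p_2,\dots]$. On $\Lambda[\zeta]$, let $S$ be multiplication by $\zeta$, let $S^*f=(f-f|_{\zeta=0})/\zeta$, and let $\mathrm{ev}_af=f|_{\zeta=a}$. Put

$$L=(1-\theta)\zeta\partial_\zeta+\sum_{k\ge1}\bigl(S^k\,k\partial_{p_k}+\theta p_k\,S^{*k}\bigr).$$

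The theorem of Nazarov and Sklyanin [NS], in the transition-measure form of [Mo, CDM], states that

$$\mathrm{ev}_0L^kP_\lambda=M_k(\lambda)P_\lambda.\tag{3}$$

Give $\Lambda$ the Jack inner product, for which $k\partial_{p_k}$ is adjoint to $\theta p_k$, and make the powers of $\zeta$ orthonormal. Let $\mathsf D$ be the total degree, with $\deg p_k=k$ and $\deg\zeta=1$. The operator $L$ preserves degree. If $f=\sum_h\zeta^hf_h$ is homogeneous of degree $d$, Cauchy–Schwarz gives

$$\Bigl\|\sum_kS^kk\partial_{p_k}f\Bigr\|^2\le d\sum_{h,k}\|k\partial_{p_k}f_h\|^2\le\theta d^2\|f\|^2.$$

So $L$ has norm at most $C_\theta d$ in degree $d$. Let $\mathcal H_\varrho$ be the completion of $\Lambda[\zeta]$ in the norm $\|e^{\varrho\mathsf D}f\|$. Then

$$\|L\|_{\mathcal H_\varrho\to\mathcal H_{\varrho'}}\le\frac{C_\theta}{\varrho-\varrho'}\qquad(\varrho'<\varrho).\tag{4}$$

For $|a|<1$ and $\varrho\ge0$, the map $\mathrm{ev}_a$ is bounded on $\mathcal H_\varrho$.

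For a Laurent series $\varphi=\sum\varphi_k\zeta^k$, let $T(\varphi)=\sum_{k\ge0}\varphi_kS^k+\sum_{k>0}\varphi_{-k}S^{*k}$. We use three standard facts about these Toeplitz operators.

- Conjugation by $e^{\varrho\mathsf D}$ replaces $\varphi(\zeta)$ by $\varphi(e^\varrho\zeta)$.
- On $\mathcal H_0$, the norm of $T(\varphi)$ is at most $\max_{|\zeta|=1}|\varphi|$, and its numerical range lies in the convex hull of $\varphi(\{|\zeta|=1\})$.
- $T(\varphi\tilde\varphi)=T(\varphi)T(\tilde\varphi)$ if $\varphi$ has no positive powers or $\tilde\varphi$ has no negative powers.

A circle centered at the origin need not separate the singularities of $v^+$ from those of $v^-$. We therefore need a formula for off-center discs.

**Proposition 5.** Let $m(\zeta)=R(\zeta-a)$ with $R>0$ and $-1<a<1$, and let $0\le\varrho_0<\varrho_1$. Suppose that $\operatorname{supp}\sigma_N'\subset m(\{|\zeta|<e^{\varrho_0}\})$, and that $t\,m(\zeta)\ne1$ for $t\in\operatorname{supp}\sigma_N$ and $|\zeta|\le e^{\varrho_1}$. Put
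$$\mathcal L=N\,T(v_N\circ m)+(1-aS^*)L.$$
Then

$$\mathbb E\prod_{j=1}^kM_{n_j}(\lambda)=\bigl\langle\mathrm{ev}_a\mathcal L^{n_k}\cdots\mathrm{ev}_a\mathcal L^{n_1}1,\,1\bigr\rangle.\tag{5}$$

The product is interpreted, using (4), on the spaces $\mathcal H_\varrho$ with $\varrho_0\le\varrho\le\varrho_1$.

*Proof.* Let $s$ be a formal variable. The Cauchy identity reads

$$\Pi:=\exp\Bigl(\theta\sum_k\frac{s^kp_k(\rho_N)p_k}k\Bigr)=\sum_\lambda s^{|\lambda|}Q_\lambda(\rho_N)P_\lambda.$$

Apply the operators $\mathrm{ev}_0L^{n_j}$ to $\Pi$ and specialize at $\rho_N'$. Conjugation by $\Pi$ adds to $L$ the operator of multiplication by $Nv_N^+(s\zeta)$. Specialization at $\rho_N'$ is the shift $p_k\mapsto p_k+p_k(\rho_N')$ followed by $\langle\cdot,1\rangle$. Conjugation by this shift adds to $L$ the operator

$$\sum_k\theta p_k(\rho_N')S^{*k}:\quad f\mapsto N\int\frac{f(\zeta)-f(t)}{\zeta-t}\,\sigma_N'(dt).$$

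We now change variables. Let $\ell:\mathbb C[\zeta]\to\Lambda$ be linear, with $\ell(1)=0$ and $\ell(\zeta^k)=p_k$. Let $\partial:\Lambda\to\Lambda[\zeta]$ be the derivation with $\partial\ell(h)=h'$. For $g\in\mathbb C[\zeta]$ and $\Phi\in\Lambda$,

$$L(g\Phi)=(1-\theta)\zeta g'\Phi+\theta\,\ell_\eta\Bigl(\frac{\zeta g(\zeta)-\eta g(\eta)}{\zeta-\eta}\Bigr)\Phi+\zeta g\,\partial\Phi,$$

where $\ell_\eta$ acts in the variable $\eta$. Deleting the factors $\zeta,\eta$ that multiply $g$ and $g'$ gives $S^*L(g\Phi)$.

Let $U$ be the algebra automorphism with $\zeta\mapsto m(\zeta)$ and $\ell(h)\mapsto\ell(h\circ m)$. By the chain rule, conjugation by $U$ replaces those factors by $\zeta-a$ and $\eta-a$. Hence $ULU^{-1}=(1-aS^*)L$. Also $U\mathrm{ev}_0=\mathrm{ev}_aU$, and $U$ preserves $\langle\cdot,1\rangle$ on $\Lambda$. The divided difference at $t$ becomes $T(1/(m-t))$. So, as formal series,

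$$\sum_\lambda s^{|\lambda|}Q_\lambda(\rho_N)P_\lambda(\rho_N')\prod_jM_{n_j}(\lambda)=H(s)A(s).\tag{6}$$

Here $A(s)$ is the right side of (5) with $v_N^+(m)$ replaced by $v_N^+(sm)$, and

$$H(s)=\exp\Bigl(-\frac{N^2}\theta\iint\frac{\log(1-stt')}{tt'}\,\sigma_N(dt)\,\sigma_N'(dt')\Bigr).$$

The discs in the hypothesis are convex and contain $0$. Therefore $A$ is analytic near $[0,1]$. For the same reason $tt'<1$ on the supports, so $H$ is analytic near $[0,1]$.

The series $H$ has nonnegative coefficients, so by Pringsheim's theorem its radius of convergence exceeds $1$. The same holds for the left side of (6), because $|M_k(\lambda)|\le C_k(1+|\lambda|)^k$. Analytic continuation to $s=1$ gives (5). ∎

## 3. Proof of Theorem 1

**Step 1: removing outliers.** For small $\delta$, the parameters that violate separation by $(c_-,c_+)$ carry mass $o(1)$ under $\sigma_N$ and $\sigma_N'$. Each carries mass at least $c/N$, so there are $o(N)$ of them.

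The two-step Jack process couples the measures with and without one parameter so that the two diagrams differ by a horizontal or vertical strip. Such a strip changes $\#\{i:\lambda_i-\theta i>x\}$ by at most $1+1/\theta$, uniformly in $x$. Removing all outliers thus changes this count by $o(N)$. We may therefore assume separation.

**Step 2: convergence.** Let $m$ map the unit disc onto the disc $D$ with diameter $[c_-,c_+]$. By (4), $N^{-1}\mathcal L\to T(v\circ m)$ in norm from $\mathcal H_\varrho$ to $\mathcal H_{\varrho'}$, for small $\varrho>\varrho'\ge0$. Formula (5) with one and two factors gives

$$N^{-k}M_k(\lambda)\to\mathrm{ev}_aT(v\circ m)^k1\qquad\text{in }L^2.$$

These limits grow at most exponentially in $k$. So the image $\bar\mu_N$ of $\mu_\lambda$ under $x\mapsto x/N$ converges weakly in probability to a compactly supported probability measure $\mu$. Let $G$ be its Cauchy transform.

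For large $|u|$, factor $u-v=f_+f_-$ on $\partial D$, with $f_+$ holomorphic and nonvanishing on $\overline D$, and $f_-$ holomorphic and nonvanishing outside $D$, including at $\infty$. Then $u-T(v\circ m)=T(f_-\circ m)T(f_+\circ m)$, and therefore

$$G(u)=\frac1{f_+(0)f_-(\infty)}=\exp\Bigl(-\frac1{2\pi i}\oint_{\partial D}\log(u-v(z))\frac{dz}z\Bigr).\tag{7}$$

Poisson kernels span a dense subspace of $L^1(\mathbb R)$. By (2), $\chi_\lambda(N\,\cdot)$ therefore converges weak-$*$ in probability to $\chi(x):=-\pi^{-1}\arg G(x+i0)$. Each particle contributes an interval of length $\theta$ to $\chi_\lambda$, so the limiting particle density is $\chi/\theta$. It remains to prove that $\pi\chi(x)=\arg z(x)$ almost everywhere.

**Step 3: the map $F$.** In the coordinate $\omega$, the disc $D$ is the right half-plane, and

$$z=c_+\frac{\omega-\omega_0}{\omega+1},\qquad\omega_0=-c_-/c_+>0.$$

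Each function $z/(1-tz)$ is an increasing Möbius function of $\omega$ with a negative pole. Each function $1/(z-t')$ is decreasing with a positive pole. Hence there is a positive measure $\varpi$, compactly supported in $\mathbb R\setminus\{0\}$ and charging both half-lines, such that

$$v(c_+)-v=\int\frac{\operatorname{sgn}b}{b-\omega}\,\varpi(db),\qquad F(\omega)=\int\Bigl(\frac{|b|}{b-\omega}-\operatorname{sgn}b\Bigr)\varpi(db).$$

Thus $F$ maps $\mathbb H$ into itself, is not an automorphism, and is bounded near $\infty$. By the Denjoy–Wolff theorem, $\omega(x)$ exists and is finite.

A solution of $v=x$ in $\mathbb H$ satisfies $F(\omega)=(v(c_+)-x)\omega$. This forces $x<v(c_+)$, and the solution is an interior fixed point. So it equals $\omega(x)$.

**Step 4: finitely supported $\sigma,\sigma'$.** Now $v$ is rational in $\omega$. Let $\omega_j$ be the roots of $v=u$. For large $u\in\mathbb H$, those near negative poles lie in $\mathbb H$, and those near positive poles lie in $-\mathbb H$. No root is real when $u\in\mathbb H$. So (7) and analytic continuation give

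$$\frac1{G(u)}=C\,(u-v(c_+))\prod_{\operatorname{Im}\omega_j>0}(\omega_0-\omega_j)\prod_{\operatorname{Im}\omega_j<0}(1+\omega_j)\qquad(u\in\mathbb H),\tag{8}$$

with a constant $C>0$. Let $u\to x\in\mathbb R$. After excluding finitely many $x$, the roots are finite, simple, and different from $0,\omega_0,-1$.

Suppose there is a nonreal pair of roots. Then (8) is a real multiple of $(\omega_0-\omega(x))(1+\overline{\omega(x)})$, and hence of $z(x)$. Since $\arg(1/G)\in[0,\pi]$, we get $\pi\chi(x)=\arg z(x)$.

Suppose instead that all roots are real. A root belongs to the first product exactly when $\partial_\omega v>0$ there. Put
$$J(\omega)=F(\omega)-(v(c_+)-x)\omega=\omega(x-v).$$
Then $J'(\omega_j)=-\omega_j\,\partial_\omega v(\omega_j)$. So every root with $J'>0$ contributes a positive factor to (8).

If $x>v(c_+)$, all roots have $J'>0$, so $G(x)>0$ and $\chi(x)=0$, as required. If $x<v(c_+)$, the only zero of $J$ with $J'<0$ is the attracting fixed point $\omega(x)$. There are three cases.

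- If $\omega(x)=0$, then $G(x)<0$.
- If $\omega(x)>0$, it belongs to the first product, and $G(x)$ has the sign of $\omega(x)-\omega_0$.
- If $\omega(x)<0$, it belongs to the second product, and $G(x)$ has the sign of $-(1+\omega(x))$.

In each case $G(x)$ has the sign of $z(x)$, as required.

**Step 5: general $\sigma,\sigma'$.** Approximate them weakly by finitely supported measures within their supports. Each approximating pair is a limit as in (L), so Step 4 applies to it. By (7) the functions $G$ converge, and hence the functions $\chi$ converge weak-$*$.

Heins's theorem [He] says that if self-maps of $\mathbb H$ converge locally uniformly to a self-map other than the identity, then their Denjoy–Wolff points converge. So the points $z(x)$ converge for $x\ne v(c_+)$.

Finally, a nonzero Denjoy–Wolff point is a nontangential fixed point, so it determines $x$. Thus $z(x)\in\{0,\infty\}$ for at most two values of $x$. Dominated convergence completes the proof. ∎

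## 4. Comparison with the Gaussian ensemble

Assume (E). We treat both parts of Theorem 2 together. Throughout, $v_N$ does not include the extra parameter of part (b).

### 4.1 Rescaling the Jack operator

Let $m$ map the unit disc onto the disc with diameter $[c_-,z_*]$. Up to an additive constant, $v\circ m$ is a positive mixture of the functions $\zeta^{\pm1}/(1-s\zeta^{\pm1})$, with $s$ in a compact subset of $(-1,1)$. For $|\zeta|=1$,

$$\operatorname{Re}\Bigl(\frac1{1-s}-\frac\zeta{1-s\zeta}\Bigr)=\frac{(1+s)\,|1-\zeta|^2}{2(1-s)\,|1-s\zeta|^2}.$$

Consequently,

$$\operatorname{Re}\bigl(v(z_*)-v(m(\zeta))\bigr)\ge c\,|1-\zeta|^2\qquad(|\zeta|=1).\tag{9}$$

In particular, $v''(z_*)>0$.

Now take the disc with the same center whose boundary passes through $z_N$, with parametrization $m_N(\zeta)=R(\zeta-a)$. Write

$$v_N(z_N)-v_N(m_N(\zeta))=\kappa\,(2-\zeta-\zeta^{-1})\,\psi(\zeta),\qquad\kappa=\tfrac12R^2v_N''(z_N).$$

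We suppress the dependence of $R,a,\kappa,\psi$ on $N$. All four converge, $\psi$ uniformly on a fixed annulus around the unit circle. We have $\psi(1)=1$, and (9) gives $\operatorname{Re}\psi\ge c>0$ on the circle for large $N$.

Splitting the Laurent series of $\log\psi$ gives $\psi=\psi_+\psi_-$ with $\psi_\pm(1)=1$. The functions $\psi_+^{\pm1}$ are holomorphic and uniformly bounded on a fixed neighborhood of the closed unit disc. The same holds for $\psi_-^{\pm1}$ on a fixed neighborhood of its exterior.

Choose integers $n\sim N\kappa/(\theta(1-a))$, and set

$$\epsilon=(\theta n)^{-1/3},\qquad d_N=N\kappa\epsilon^2,\qquad g_N=\frac{\epsilon^3}{(1-a)^2\psi_+(a)\psi_-(\infty)}>0.$$

Since $z_N=R(1-a)$, we have $\epsilon d_N\sim1-a$ and $s_N\sim\theta^{2/3}d_N$.

In part (a), put $y=0$ and $V=0$. In part (b), put
$$y=m_N^{-1}(\alpha_N^\circ),\qquad V=\epsilon\theta\sum_{k\ge1}y^{k-1}S^{*k}.$$
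In that case $1-y=(1-a)(1-\alpha_N^\circ/z_N)$, so $n^{1/3}(1-y)\to w$.

The operator of Proposition 5, with the extra parameter included in part (b), satisfies $(\mathcal L-E_N)/d_N=W-K$, where

$$K=\epsilon^{-2}T\bigl((2-\zeta-\zeta^{-1})\psi\bigr),\qquad W=\frac{1-aS^*}{\epsilon d_N}\,\epsilon L+\frac{y-a}{\epsilon d_N}\,V.\tag{10}$$

Let $\xi_N$ be the image of $\mu_\lambda/g_N$ under $x\mapsto(x-E_N)/d_N$, and put $X_N(t)=\int e^{tx}\xi_N(dx)$.

### 4.2 The Gaussian operator

Let $\mathsf H$ be the symmetric $n\times n$ tridiagonal matrix with independent entries, $N(0,1/\theta)$ on the diagonal and $\chi_{\beta(n-i)}/\sqrt\beta$ next to it. Add $y\sqrt n$ to its $(1,1)$ entry. Let $x_1>\dots>x_n$ be the eigenvalues of $\theta\sqrt n\,\mathsf H$.

By [RRV] and [BV, Theorem 1.5], the variables $\epsilon(x_i-2\theta n)$ converge jointly to $\theta^{2/3}\mathfrak a_i^w$, where $w=\infty$ in part (a). Thus, in the vague topology,

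$$\xi_N^G:=\theta\sum_i\delta_{\epsilon(x_i-2\theta n)}\ \Rightarrow\ \xi:=\theta\sum_i\delta_{\theta^{2/3}\mathfrak a_i^w}.\tag{11}$$

Define $X_N^G(t)$ and $X(t)$ as the integrals of $e^{tx}$ against these measures.

Let $\mathcal D_i=\partial_{y_i}+\theta\sum_{j\ne i}(y_i-y_j)^{-1}(1-(ij))$ be the Dunkl operators. Let $\mathsf B(x;\mathbf y)$ be the multivariate Bessel function, which is entire and symmetric in $\mathbf y$ and bounded by $e^{|x||\mathbf y|}$. We use three standard identities [Rö, Fo]:

1. $\sum_i\mathcal D_i^k\mathsf B=p_k(x)\mathsf B$.
2. For the unshifted matrix, $\mathbb E\,\mathsf B(x;\mathbf y)=e^{\theta np_2(\mathbf y)/2}$.
3. $\mathsf B(x;y,0,\dots,0)=\mathbb E_q\,e^{y\sum q_ix_i}$, where $q$ is Dirichlet$(\theta,\dots,\theta)$.

For the unshifted matrix, $\theta\sqrt n\,\mathsf H_{11}=\sum q_ix_i$ with such a $q$ independent of $x$ [DE]. Shifting this Gaussian entry is an exponential tilt. So the law of $x$ for general $y$ has density $e^{-\theta ny^2/2}\mathsf B(x;y,0,\dots,0)$ with respect to its law for $y=0$. Hence

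$$\mathbb E\prod_jp_{n_j}(x)=e^{-\theta np_2/2}\prod_j\Bigl(\sum_i\mathcal D_i^{n_j}\Bigr)e^{\theta np_2/2}\Big|_{\mathbf y=(y,0,\dots,0)}.\tag{12}$$

Send $\zeta\mapsto y_1$ and $p_k\mapsto p_k(\mathbf y)$. Directly from the definition,

$$\mathcal D_1(g\Phi)=(1-\theta)g'\Phi+g\,\partial\Phi+\theta\sum_{j=1}^n\frac{g(\zeta)-g(y_j)}{\zeta-y_j}\,\Phi=S^*(\theta n+L)(g\Phi),$$

where the term $j=1$ means $g'(\zeta)$. The remaining operations in (12) translate as follows.

- Conjugation by the Gaussian factor adds $\theta nS$.
- Summation over $i$ sends $\zeta^h\Phi$ to $p_h\Phi$, with $p_0=n$. This is the map $\theta^{-1}\mathrm{ev}_0(\theta n+L)$.
- Evaluation at $(y,0,\dots,0)$ amounts to replacing $L$ by $L+\theta\sum_ky^kS^{*k}$ and pairing with $1$.

Put

$$\nabla=1-S,\quad\nabla^*=1-S^*,\quad\Delta=\nabla^*\nabla,\quad K_0=\epsilon^{-2}\Delta,\quad W^\circ=\epsilon L+yV,\quad W_0=S^*W^\circ.$$

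For polynomials $h_j$, (12) becomes

$$\mathbb E\prod_j\xi_N^G(h_j)=\Bigl\langle\prod_j\bigl[\epsilon^{-3}\mathrm{ev}_0(1+\epsilon^2W^\circ)\,h_j(W_0-K_0)\bigr]1,\,1\Bigr\rangle.\tag{13}$$

### 4.3 Toeplitz semigroups

Write $\|\cdot\|_r$ for vector and operator norms on $\mathcal H_{r\epsilon}$, and $\|\cdot\|_{r\to r'}$ for operator norms between two such spaces. Define

$$\mathsf{In}(t)=\epsilon^{-3/2}\psi_-(\infty)\,e^{-tK}\mathrm{ev}_0,\qquad\mathsf{Out}(t)=\epsilon^{-3/2}(1-a)^2\psi_+(a)\,\mathrm{ev}_ae^{-tK}.$$

Let $\mathsf{In}_0,\mathsf{Out}_0$ be the same operators for $\psi=1$ and $a=0$.

**Lemma 6.** Fix $r_1,t_*>0$. For large $N$, uniformly in $|r|\le r_1$ and $0<t\le t_*$,

$$\|e^{-tK}\|_r\le e^{Ct},\qquad\|\mathsf{In}(t)\|_r+\|\mathsf{Out}(t)\|_r\le Ct^{-3/4}.$$

The same bounds hold with subscript $0$. For fixed $t>0$, the operators

$$e^{-tK}-e^{-tK_0},\quad e^{-tK_0}\nabla^*,\quad\mathsf{In}(t)-\mathsf{In}_0(t),\quad\mathsf{Out}(t)-\mathsf{Out}_0(t)$$

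tend to zero in $\|\cdot\|_r$.

*Proof.* All these operators act only on $\zeta$, so we work with scalar series in $\zeta$. We drop the subscript $r$. Transposition replaces $r$ by $-r$ and a symbol $\varphi(\zeta)$ by $\varphi(1/\zeta)$. It turns $\mathrm{ev}_a$ into the vector $k_a=(1-a\zeta)^{-1}$.

*Sector bound.* After conjugation by the weight, the symbol of $K$ on the unit circle is

$$\epsilon^{-2}|1-\zeta|^2\psi(\zeta)+O\bigl(\epsilon^{-1}|1-\zeta|+1\bigr).$$

Since $\operatorname{Re}\psi\ge c$, there are $C_0>0$ and $\vartheta<\pi/2$ such that the numerical ranges of $K+C_0$ and $K_0+C_0$ lie in the sector $|\arg|\le\vartheta$. This gives the first bound.

Let $\Gamma$ consist of the two rays from $C_0+1$ at angles $\pm\vartheta'$, where $\pi/2<\vartheta'<\pi-\vartheta$. On $\Gamma$ we have $|u|\ge c$, and the resolvents $\mathcal R=(u+K)^{-1}$ and $\mathcal R_0=(u+K_0)^{-1}$ have norm at most $C/|u|$. Moreover,

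$$e^{-tK}=\frac1{2\pi i}\int_\Gamma e^{tu}\mathcal R\,du,\tag{14}$$

and likewise for $K_0$.

*Bounds for $\mathcal R_0$.* For every $f$,

$$\|\nabla f\|^2\le C\bigl(\|f\|\|\Delta f\|+\epsilon^2\|f\|^2\bigr),\qquad|f(0)|^2\le C\bigl(\|\nabla f\|\|\Delta f\|+\epsilon\|\nabla f\|^2\bigr).\tag{15}$$

For the first inequality, conjugation by the weight changes $\nabla$ by $O(\epsilon)$ and the self-adjoint part of $\Delta$ by $O(\epsilon^2)$. For the second, apply the identity $|g(0)|^2=\|g\|^2-e^{2r\epsilon}\|S^*g\|^2$ to $g=\nabla f$.

Since $\Delta$ is bounded and $\Delta\mathcal R_0=\epsilon^2(1-u\mathcal R_0)$, we have $\|\Delta\mathcal R_0\|\le C\min(\epsilon^2,|u|^{-1})$. Now (15) and transposition give

$$\|\nabla\mathcal R_0\|+\|\mathcal R_0\nabla^*\|\le C\epsilon|u|^{-1/2},\qquad\|\mathcal R_01\|\le C\epsilon^{3/2}|u|^{-1/4}.$$

The identity $(1-a)^2k_a=1-a\Delta k_a$ then yields

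$$\|(1-a)^2\mathcal R_0k_a-\mathcal R_01\|\le C\epsilon^2,\qquad\|\mathcal R_0k_a\|\le C\epsilon^{3/2}|u|^{-1/4}.$$

One more application of (15) gives $\|\nabla\mathcal R_0k_a\|\le C\epsilon^{7/4}$.

*Comparison.* Put $\Psi_\pm=T(\psi_\pm)$. Then $K=\Psi_-K_0\Psi_+$, so
$$u+K=\Psi_-(u+K_0)\Psi_++uT(1-\psi).$$
It follows that

$$\mathcal R=\bigl(1-u\mathcal R\,T(1-\psi)\bigr)\Psi_+^{-1}\mathcal R_0\Psi_-^{-1}.$$

The functions $1-\psi$ and $\psi_\pm^{-1}-1$ vanish at $\zeta=1$. Dividing them by $1-\zeta$ or $1-\zeta^{-1}$, we obtain

$$\mathcal R=(1+Z\nabla)\,\mathcal R_0\Psi_-^{-1},\qquad\Psi_-^{-1}=1+\nabla^*Z',\qquad\|Z\|+\|Z'\|\le C.$$

Also $\Psi_-k_a=\psi_-(1/a)k_a$, because $S^*k_a=ak_a$. Therefore

$$\|\mathcal R-\mathcal R_0\|\le C\epsilon,\qquad\|\mathcal Rk_a\|\le C\epsilon^{3/2}|u|^{-1/4},$$
$$\|(1-a)^2\psi_-(1/a)\,\mathcal Rk_a-\mathcal R_01\|\le C\epsilon^{7/4}.$$

For $\mathsf{In}$, use these estimates with $a$ replaced by $0$. For $\mathsf{Out}$, use them for the transpose of $K$, where $\psi_-(1/a)$ becomes $\psi_+(a)$. Insert them into (14), noting that $\int_\Gamma|e^{tu}||u|^{-1/4}|du|\le Ct^{-3/4}$. This proves the remaining claims. ∎

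### 4.4 Comparison of moments

**Proposition 7.** For every $t_*>0$ there are $C,N_0$ such that

$$\mathbb E\prod_{j=1}^kX_N(t_j)\le C^k\prod_{j=1}^kt_j^{-3/2}\tag{16}$$

for all $N\ge N_0$, all $k$, and all $t_j>0$ with $\sum t_j\le t_*$. For fixed $t_1,\dots,t_k>0$,

$$\mathbb E\prod_jX_N(t_j)-\mathbb E\prod_jX_N^G(t_j)\to0.\tag{17}$$

*Proof.* Fix $r_0\ge1$ with $|y|\le e^{(r_0-1)\epsilon}$ for all large $N$. For $r\geq r_0$,
$$\|V\|_r\le\frac{\theta\epsilon}{e^{r\epsilon}-|y|}\le\frac\theta{r-r_0+1}.$$
Together with (4), this shows that each of $\epsilon L,V,W,W^\circ,W_0$ satisfies

$$\|\cdot\|_{r\to r'}\le\frac{C_1}{r-r'}\qquad(r_0\le r'<r).$$

The constant $C_1$ does not depend on an upper bound for $r$. Put $C_2=2eC_1$ and $r_1=r_0+C_2t_*$. For large $N$, Proposition 5 applies with $\varrho_0=r_0\epsilon$ and $\varrho_1=r_1\epsilon$.

*Exponentiation.* We regard $e^{t(W-K)}$ as an operator from index $r$ to index $r-C_2t$, both in $[r_0,r_1]$. In a word containing $l$ copies of $W$, we divide this loss equally among them, as in Ovsyannikov's method. Each copy then has norm at most $l/(2et)$.

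In the exponential series, the words with $l$ copies of $W$ and $j$ copies of $K$ contribute at most

$$\frac{\bigl(t\sup_{r_0\le r\le r_1}\|K\|_r\bigr)^j}{j!}\cdot\frac{(l/2e)^l}{l!}.$$

So the series converges absolutely. Applying (5) to even powers shows that $\mathbb E\prod_j\int\cosh(t_jx)\,\xi_N(dx)<\infty$. Dominated convergence now gives

$$\mathbb E\prod_jX_N(t_j)=\langle\mathcal Z(t_k)\cdots\mathcal Z(t_1)1,1\rangle,\qquad\mathcal Z(t)=g_N^{-1}\mathrm{ev}_a\,e^{t(W-K)}\,\mathrm{ev}_0.$$

*Uniform bound.* Grouping the words by $l$ gives the Dyson series

$$\mathcal Z(t)=\mathsf{Out}(\tfrac t2)\,\mathsf{In}(\tfrac t2)+\sum_{l\ge1}\int_{\substack{u_i>0\\u_0+\dots+u_l=t}}\mathsf{Out}(u_0)\,We^{-u_1K}W\cdots e^{-u_{l-1}K}W\,\mathsf{In}(u_l)\,du.\tag{18}$$

By Lemma 6 and the Dirichlet integral, the term of order $l\ge1$ has norm at most

$$C\Bigl(\frac l{2et}\Bigr)^l\frac{\Gamma(1/4)^2\,t^{l-3/2}}{\Gamma(l-1/2)}\le C'\,l\,2^{-l}\,t^{-3/2}.\tag{19}$$

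Hence $\|\mathcal Z(t)\|_{r\to r-C_2t}\le Ct^{-3/2}$. Start at index $r_1$ and use $\|1\|_{r_1}=1$. This proves (16).

*Comparison.* Now fix $k$, and enlarge $r_1$ by $k$ to allow one extra unit of loss per factor. The same argument extends (13) to $h_j(x)=e^{t_jx}$.

The Dyson series with only the factor $\mathsf{In}_0$ gives $\|e^{t(W_0-K_0)}\mathrm{ev}_0\|_{r\to r-C_2t}=O(\epsilon^{3/2})$. So the term $\epsilon^2W^\circ$ in (13) contributes $O(\epsilon^{1/2})$ to each factor. The rest of the factor is the series (18) with subscripts $0$.

By (10) and $\epsilon d_N\sim1-a$, and since $y\to1$ when $V\ne0$,

$$W-W_0=\bigl(o(1)+O(1)\nabla^*\bigr)\epsilon L+\bigl(o(1)+O(1)\nabla^*\bigr)V,$$

with scalar coefficients. Lemma 6 therefore gives $\|e^{-uK}W-e^{-uK_0}W_0\|_{r\to r'}\to0$ for fixed $u>0$ and $r'<r$.

Write the integrand in (18) as

$$\mathsf{Out}(u_0/2)\,(e^{-u_0K/2}W)\,(e^{-u_1K}W)\cdots(e^{-u_{l-1}K}W)\,\mathsf{In}(u_l).$$

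For fixed $u_i$, each factor is bounded and differs from its Gaussian counterpart by $o(1)$. The same holds for the term of order zero. The estimates leading to (19) allow dominated convergence in the $u_i$ and in $l$. This proves (17). ∎

## 5. Proof of Theorem 2

**Step 1: $\xi_N\Rightarrow\xi$ vaguely.** By Proposition 7, every moment of $X_N^G(t)$ is bounded as $N\to\infty$. Also

$$\int_{|x|>M}e^{tx}\,\xi_N^G(dx)\le e^{-tM/2}\bigl(X_N^G(t/2)+X_N^G(2t)\bigr).$$

So (11) implies convergence of the joint moments of $X_N^G$ to those of $X$. By (17),
$$\mathbb E\prod_jX_N(t_j)\to\mathbb E\prod_jX(t_j).$$

Apply the continuity theorem for moment generating functions to the finite measures $e^{x_1+\dots+x_k}\,\mathbb E\,\xi_N^{\otimes k}$. It gives $\mathbb E\,\xi_N(h)^k\to\mathbb E\,\xi(h)^k$ for every nonnegative $h\in C_c(\mathbb R)$.

We have $\xi(h)\le C_hX(1/k)$, with $C_h$ independent of $k$. So (16) with $t_*=1$ gives $\mathbb E\,\xi(h)^k\le C^kk^{3k/2}$. These moments $m_k$ satisfy Carleman's condition $\sum_km_k^{-1/(2k)}=\infty$ for laws on $[0,\infty)$. Hence $\xi_N(h)\Rightarrow\xi(h)$ for all such $h$, which is equivalent to $\xi_N\Rightarrow\xi$ [Ka, Theorem 4.11].

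We also record a consequence of (16). For large $N$ and all $M\ge1$,

$$\mathbb E\,\xi_N([-M,\infty))\le e\,\mathbb EX_N(1/M)\le CM^{3/2}.\tag{20}$$

**Step 2: the Cauchy transform near the edge.** We claim that, for fixed $u\in\mathbb H$,

$$q_N(u):=G_\lambda(E_N+d_Nu)/g_N\to1\qquad\text{in probability}.\tag{21}$$

Step 2 of Section 3 gives $\bar\mu_N\to\mu$. It applies in part (b) too, with $c_+$ slightly larger than $z_*$.

Put $E=v(z_*)$. In (7), deform the contour to the circle with diameter $[c_-,z_*]$. By (9), the right side of (7) is then analytic for $\operatorname{Re}u>E$. So $\mu$ is supported in $(-\infty,E]$. Let $u\downarrow E$ and use the factorization
$$E-v\circ m=\kappa\,(1-\zeta)\psi_+\cdot(1-\zeta^{-1})\psi_-,$$
with the limiting values of $\kappa,a,\psi_\pm$. This gives

$$\int\frac{\mu(dx)}{E-x}=\frac1{\kappa(1-a)\psi_+(a)\psi_-(\infty)}=\lim_{N\to\infty}Ng_N\in(0,\infty).\tag{22}$$

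Using a continuous cutoff, split

$$NG_\lambda(E_N+d_Nu)=\int\frac{\bar\mu_N(dx)}{(E_N+d_Nu)/N-x}$$

into a part with $|x-E_N/N|\ge\delta$ and a part with $|x-E_N/N|\le2\delta$. The first part converges in probability to (22) as $N\to\infty$ and then $\delta\to0$. By (20), the expected modulus of the second is at most

$$\frac{Ng_N}{d_N}\,\mathbb E\int_{|x|\le2\delta N/d_N}\frac{\xi_N(dx)}{|u-x|}\le\frac C{d_N}\Bigl(1+\sqrt{\delta N/d_N}\Bigr)\le C'\sqrt\delta+o(1),$$

because $d_N^3\asymp N$. This proves (21).

**Step 3: from the transition measure to the particles.** Let $\eta_N(dx)=d_N\,\chi_\lambda(E_N+d_Nx)\,dx$. This measure spreads mass $\theta$ over an interval of length $\theta/d_N$ at each rescaled particle. By the definition of $\xi_N$ and by (2),

$$\xi_N(\mathsf P_u)=-d_N\operatorname{Im}q_N(u),\qquad\eta_N(\mathsf P_u)=-d_N\arg q_N(u).$$

The first quantity is tight by (20). Their ratio tends to $1$ in probability by (21). So $\eta_N(\mathsf P_u)-\xi_N(\mathsf P_u)\to0$ in probability.

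The functions $\mathsf P_u/\mathsf P_i$ are the Poisson kernels of the circle $\mathbb R\cup\{\infty\}$, so their span is dense in its continuous functions. Any $h\in C_c(\mathbb R)$ is therefore within $\delta\,\mathsf P_i$ of a finite combination of the $\mathsf P_u$, for every $\delta>0$. It follows that $\eta_N(h)-\xi_N(h)\to0$ in probability. Since $\theta/d_N\to0$, Step 1 yields

$$\sum_i\delta_{(\lambda_i-\theta i-E_N)/d_N}\Rightarrow\sum_i\delta_{\theta^{2/3}\mathfrak a_i^w}\qquad\text{vaguely}.\tag{23}$$

**Step 4: no particle escapes to $+\infty$.** Put $\hat x=(\lambda_1-E_N)/d_N$. On the event $\hat x\ge0$, (2) and (22) give

$$X_N(1)\ge\frac{\theta e^{\hat x}}{g_N(\lambda_1+\theta)}\ge\frac{c\,e^{\hat x}}{1+\hat x}.$$

By (16), $\max(\hat x,0)$ is tight. Together with (23), this gives joint convergence of any fixed number of the largest particles. Finally, $\theta i/d_N\to0$ for fixed $i$, and $s_N\sim\theta^{2/3}d_N$. ∎

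## 6. Several times and fixed size

### Proof of Theorem 3

Use the same $n$ and $\epsilon$ at all times. The discs of Section 4.1 are concentric; denote their radii by $R_j$.

*The Jack formula.* Let $\Pi_\pi$ be the series $\Pi$ of Proposition 5, formed with a specialization $\pi$. The skew Cauchy identity says
$$\Pi_\pi P_\nu=\sum_\lambda s^{|\lambda|-|\nu|}Q_{\lambda/\nu}(\pi)P_\lambda.$$
To compute mixed moments, start with $\Pi_{\pi_N^1}$ and apply the operators (3) for $\lambda^1$. Then multiply by $\Pi_{\pi_N^2}$, apply the operators for $\lambda^2$, and continue in this way. At the end, specialize at $\rho_N'$.

In the proof of Proposition 5, the operators at time $j$ are now conjugated by $\Pi_{\rho_N^j}$ and by the automorphism $U_j$ of the $j$th disc. The analytic continuation is unchanged. We obtain (5), with the operators belonging to $(\rho_N^j,\rho_N')$ at time $j$. Between times $j$ and $j+1$ there is one new factor,

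$$U_{j+1}U_j^{-1}=(R_{j+1}/R_j)^{\mathsf D}=e^{-b_j\epsilon\mathsf D}.$$

Since $R_j-R_{j+1}=z_N^j-z_N^{j+1}$, the hypothesis gives $b_j\to\theta^{1/3}(\tau_{j+1}-\tau_j)$.

*The Gaussian formula.* Let $T_j=1+2\tau_jn^{-1/3}$ and $x^j=\sqrt{\theta n/T_j}\,Y(T_j)$. Dyson Brownian motion is the radial Dunkl process, so $e^{-Tp_2(\mathbf y)/2}\mathsf B(Y(T);\mathbf y)$ is a martingale [Rö]. With $q_j=\sqrt{T_j/T_{j+1}}$, this and the scaling relation $\mathsf B(cx;\mathbf y)=\mathsf B(x;c\mathbf y)$ give

$$\mathbb E\bigl[e^{-\theta np_2(\mathbf y)/2}\mathsf B(x^{j+1};\mathbf y)\,\big|\,x^1,\dots,x^j\bigr]=e^{-\theta np_2(q_j\mathbf y)/2}\,\mathsf B(x^j;q_j\mathbf y).$$

So (13), with $y=0$, holds for mixed moments once $q_j^{\mathsf D}=e^{-b_j'\epsilon\mathsf D}$ is inserted between consecutive times. Here $b_j'$ has the same limit as $b_j$.

*Conclusion.* For large $N$ the inserted operators are contractions, and

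$$\|e^{-b_j\epsilon\mathsf D}-e^{-b_j'\epsilon\mathsf D}\|_{r\to r-1}\le|b_j-b_j'|\to0.$$

After enlarging $r_1$ by $p$, the proof of (17) applies to mixed moments.

Apply Step 1 of Section 5 to the sums $\sum_j\xi_N^j(h_j)$ with $h_j\geq0$, using (1) in place of (11). Their limiting moments are at most $C^kk^{3k/2}$ by Minkowski's inequality. Hence the measures $\xi_N^j$ converge jointly. Steps 2–4 give approximations in probability and tightness at each time separately, so they preserve joint convergence. ∎

### Proof of Corollary 4

Let $\rho_N'$ be Plancherel with parameter $\gamma$. Then $|\lambda|$ is Poisson with mean $\theta\gamma p_1(\rho_N)$, and the law of $\lambda$ given its size does not depend on $\gamma$.

Write the Pieri rule as $p_1P_\nu=\sum_\lambda\varkappa(\nu,\lambda)P_\lambda$, where $\varkappa\ge0$ and $\lambda$ is $\nu$ with one box added. The conditional laws are the marginals of the increasing Markov chain started at the empty partition, with transition probabilities

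$$\frac{\varkappa(\nu,\lambda)\,P_\lambda(\rho_N)}{p_1(\rho_N)\,P_\nu(\rho_N)}.$$

Take $\gamma^\pm=N\gamma_0\pm N^{1/6}$, and stop the chain at the two corresponding Poisson times. Their means differ from $k_N$ by order $N^{7/6}$, and their standard deviations are $O(N)$. With probability tending to one, the diagram of size $k_N$ therefore lies between the two stopped diagrams.

Both stopped diagrams satisfy Theorem 2(a), with centerings $E_N+O(N^{1/6})=E_N+o(s_N)$. This proves the first claim.

For the Jack–Plancherel measure, take $N=\sqrt{k/\theta}$ and both specializations Plancherel with $\gamma=N$. Then $v(z)=\theta(z+1/z)$, so $E_N=2\sqrt{\theta k}$ and $s_N=\theta^{5/6}k^{1/6}$. ∎
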